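\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\epsilon}

\title{Approximate Shortest Paths in a Constant Number\\ of Massively Parallel Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm for $(1+\eps)$-approximate Single-Source Shortest Paths (SSSP) in unweighted undirected graphs that takes $O(1/\eps^2)$ rounds in the massively parallel computation (MPC) model. On a graph with $n$ vertices and $m$ edges, it uses $O(n)$ memory per machine and $O(m+n^{1+\rho})$ total memory, for any constant $\rho>0$. The best previous bounds in near-linear MPC with subquadratic total memory were $\poly(\log\log n)$ rounds for a $(1+\eps)$-approximation and $O(\log\log n)$ rounds for any constant approximation. With polynomially bounded edge weights, our algorithm takes $O(\log\log\log n+1/\eps^2)$ rounds.

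Within the same round bounds we obtain a randomized construction of distance oracles with stretch $(1+\eps)(2r-1)$ and size $\tilde O(n^{1+1/r})$. We also obtain a randomized constant-round $(2+\eps)$-approximation for unweighted All-Pairs Shortest Paths in the Congested Clique.

The main new tool distributes short paths among the machines so that, by enumerating only $n^{\rho}$ possibilities, we can assemble on one machine an approximation of any long path that stays in a small ball.
\end{abstract}

\tableofcontents

\section{Introduction}

The massively parallel computation (MPC) model \cite{KSV10,GSZ11} describes a cluster of machines, none of which can hold the whole input. The machines exchange messages in synchronous rounds, and the cost of an algorithm is its number of rounds. For a graph with $n$ vertices and $m$ edges, the model is called \emph{sublinear}, \emph{linear} or \emph{near-linear} when each machine has $n^{1-\Omega(1)}$, $O(n)$ or $\tilde O(n)$ words of memory, respectively.

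\paragraph{Algorithms for the MPC Model.}
With linear memory, several basic problems can be solved in a constant number of rounds, even deterministically. These include minimum spanning tree \cite{Now21}, coloring \cite{CDP21} and spanners \cite{DFKL21,CDMV26}. With sublinear memory, the 1-vs-2 cycles conjecture predicts $\Omega(\log n)$ rounds for connectivity, and hence for approximating distances.

\paragraph{Distance Computation in MPC.}
A spanner that fits on one machine gives an $O(\log n)$-approximation of all distances in $O(1)$ rounds \cite{DFKL21,FHO22,CDMV26}. PRAM algorithms give $(1+\eps)$-approximate Single-Source Shortest Paths (SSSP) in $\poly(\log n)$ rounds \cite{Li20,ASZ20}. Dory and Matar \cite{DM24} obtained $(1+\eps)$-approximate SSSP for unweighted graphs in $\tilde O(\log\log n/(\eps\rho))^{1/\rho+2}$ rounds of near-linear MPC, with total memory $\tilde O((m+n^{1+\rho})n^\rho)$. Cho, Dory, Maus and de Vos \cite{CDMV26} derandomized this result. Recently, Chang and Quek \cite{CQ26} obtained an $O(1/\rho^2)$-approximation for weighted graphs in $O(\log\log n)$ rounds, with total memory $\tilde O(m+n^{1+\rho})$.

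The Congested Clique is a stronger model, with no restriction on memory. There, Dory and Parter \cite{DP22} gave a $(2+\eps)$-approximation for unweighted All-Pairs Shortest Paths (APSP) in $\poly(\log\log n)$ rounds. Bui, Chandra, Chang, Dory and Leitersdorf \cite{BCCDL24} gave a $(7^4+\eps)$-approximation for weighted APSP in $O(\log\log\log n)$ rounds, and asked whether a constant approximation is possible in $O(1)$ rounds. To our knowledge, the following question has been open in both models, even for unweighted graphs and a single source.

\begin{question}\label{q:main}
Can shortest paths be approximated within a constant factor, or even within $1+\eps$, in a constant number of rounds?
\end{question}

\subsection{Our Contribution}

We give a positive answer to Question~\ref{q:main} for unweighted graphs. Throughout, input graphs are undirected and have integer weights in $[1,W]$, where $W\le n^{O(1)}$. Put
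\[
T_W=\log\log\bigl(4+\min\{W,\log n\}\bigr).
\]
Thus $T_W=O(1)$ for unweighted graphs, and $T_W=O(\log\log\log n)$ for all graphs.

\paragraph{Single-Source Shortest Paths.} Our main result is the following.

\begin{theorem}\label{thm:sssp}
Fix a constant $\rho\in(0,1/2]$, and let $\eps\in[1/\log n,1]$. There is a deterministic algorithm that computes $(1+\eps)$-approximate SSSP in $O(T_W+1/\eps^2)$ rounds of linear MPC, with total memory $O(m+n^{1+\rho})$. In particular, it takes $O(1/\eps^2)$ rounds on unweighted graphs.
\end{theorem}

The table compares the MPC results for constant $\eps$ and $\rho$.

\begin{center}\small
\begin{tabular}{llllll}
\hline
 & Stretch & Weighted & Rounds & Total memory & Deterministic\\
\hline
\cite{DM24} & $1+\eps$ & no & $\poly(\log\log n)$ & $\tilde O((m+n^{1+\rho})n^\rho)$ & no\\
\cite{CDMV26} & $1+\eps$ & no & $\poly(\log\log n)$ & $\tilde O((m+n^{1+\rho})n^\rho)$ & yes\\
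\cite{CQ26} & $O(1)$ & yes & $O(\log\log n)$ & $\tilde O(m+n^{1+\rho})$ & no\\
Theorem~\ref{thm:sssp} & $1+\eps$ & no & $O(1)$ & $O(m+n^{1+\rho})$ & yes\\
Theorem~\ref{thm:sssp} & $1+\eps$ & yes & $O(\log\log\log n)$ & $O(m+n^{1+\rho})$ & yes\\
\hline
\end{tabular}
\end{center}

The total memory is linear in the input whenever $m\ge n^{1+\rho}$. Theorem~\ref{thm:mssp} extends the result to many sources.

\paragraph{All-Pairs Shortest Paths.}
The speedup carries over to the distance oracles of \cite{DM24}, and extends them to weighted graphs.

\begin{theorem}\label{thm:oracle}
Let $\rho$ and $\eps$ be as above, and fix an integer $r\ge2$. With high probability (w.h.p.), a distance oracle of size $\tilde O(n^{1+1/r})$ and stretch $(1+\eps)(2r-1)$ can be built in $O(T_W+1/\eps^2)$ rounds of linear MPC, with total memory $\tilde O((m+n^{1+\rho})n^{1/r})$. A query takes $O(1)$ rounds.
\end{theorem}

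In the Congested Clique, we answer the question of \cite{BCCDL24} for unweighted graphs.

\begin{theorem}\label{thm:clique}
Fix $\eps>0$. In the Congested Clique, $(1+\eps)$-approximate SSSP and $O(1)$-approximate APSP can be computed deterministically in $O(T_W)$ rounds. W.h.p., APSP can be approximated within $2+\eps$ in $O(1)$ rounds in unweighted graphs, and within $3+\eps$ in $O(\log\log\log n)$ rounds in weighted graphs.
\end{theorem}

A factor below $2$ would give an equally fast algorithm for Boolean matrix multiplication; see the discussion in \cite{BCCDL24}.

\paragraph{What remains open.}
We do not obtain $O(1)$ rounds for arbitrary polynomial weights, nor total memory $\tilde O(m)$ for very sparse graphs. The algorithms of \cite{DM24,CDMV26} need only one large machine. Ours uses many machines of linear memory, so it gives no improvement in that heterogeneous setting. Our constants are large, and we have not tried to optimize them.

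\section{Technical Overview}

Let $k=n^{\delta}$ for a small constant $\delta$. The central task is local. Given a radius $R$, each vertex must either learn its ball of radius $R$, or exhibit $k$ vertices within distance $gR$. We call $g$ the \emph{gap}. The method of \cite{BCCDL24} reduces a gap $g$ to $O(\sqrt g)$ in $O(1)$ rounds. Starting from $g=O(\log n)$, it needs $\Theta(\log\log\log n)$ repetitions to reach a constant. We apply it a constant number of times, and then reach a constant gap in one further step.

\paragraph{Guessing Paths Page by Page.}
Suppose that a graph has $nD$ edges. Split them into about $D$ \emph{pages}, and give every sequence of $h$ pages to some machine. Then every path of $h$ edges lies on one machine. This takes about $D^h$ machines, which is affordable for $D=k^{1/h}$, but it advances only $h$ edges.

We want each guess to supply a whole segment of length $s=R/h$. We may assume that balls of radius $s$ are known, so the segments can be listed. However, there can be far more than $nD$ of them. We therefore keep each segment as a path in a sparse graph, and let many segments share the edges of one page. To do so, we cover the segments by clusters that overlap $Q$ times on average. Storing the clusters takes about $QD$ pages, \emph{regardless of the number of segments}. Ball growing gives such clusters with radius $O(s\log_Q n)$. For $Q=k^{1/h}$, this radius is $O(R)$ and there are only $k^{O(1)}$ sequences of $h$ pages. A cluster that is too large to store exhibits $k$ vertices within distance $O(R)$, which is also an acceptable answer.

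\paragraph{Computing the Clusters.}
The segments do not fit on one machine, so we cannot run ball growing on them directly. We let each vertex choose a radius at which its ball has at least $K$ and at most $K^{O(1)}$ vertices, for some $K$ from a short list. Projecting onto a hitting set leaves at most $n/\sqrt K$ vertices and $nK^{O(1)}$ segments. Ball growing on a cut sparsifier now covers all but a $K^{-\Omega(1)}$ fraction of the segments. A constant number of repetitions covers them all.

\paragraph{From a Constant Gap to Near-Exact Distances.}
A constant gap yields a graph with $O(n)$ edges that approximates all distances outside the known balls within a constant factor. We use it to choose regions of size $n/k^{O(1)}$ and a set of $k^{O(1)}$ landmarks. Multiplicative weights give near-exact distances inside each region. A path that crosses many regions passes relatively close to a landmark, and the graph of landmarks fits on one machine.

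\paragraph{Comparison to Previous Approaches.}
Section~\ref{sec:framework} is a deterministic, low-memory version of the method of \cite{BCCDL24}. Guessing single edges, skeleton graphs, and extracting exact balls from approximate ones all appear there, and the last two are used in MPC in \cite{CQ26}. The main new step is Section~\ref{sec:gap}. Its ingredients are an emulator in the style of \cite{TZ06,BP20,EGN22}, ball growing \cite{AP90}, and filtering \cite{LMSV11}. The multiplicative weights procedure in Section~\ref{sec:sssp} is that of Assadi, Hoppenworth and Sundaresan \cite{AHS25}, with cut sparsifiers in place of their random samples. The landmarks form a density net in the sense of \cite{CDG06}. Section~\ref{sec:apsp} adapts reductions from \cite{TZ05,CDKL21,DP22}.

\subsection{Outline}
Section~\ref{sec:framework} defines the local task and gives the square-root reduction of the gap. Section~\ref{sec:gap} makes the gap constant. Section~\ref{sec:sssp} proves Theorem~\ref{thm:sssp}, and Section~\ref{sec:apsp} proves Theorems~\ref{thm:oracle} and~\ref{thm:clique}.

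\subsection{Preliminaries}

Let $G=(V,E,w)$ with $V=\{1,\dots,n\}$. We write $d$ for distance in $G$, and $B(v,R)=\{u:d(v,u)\le R\}$. A subscript indicates a different graph. Logarithms are to base $2$. A \emph{scale} is a number in $\{1,2,4,\dots\}$. In a graph with edge lengths, we discard loops and keep only the shortest of any parallel edges.

\paragraph{The Model.}
Each machine holds $O(n)$ words of $O(\log n)$ bits, and sends and receives $O(n)$ words per round. As usual, local running time is not charged. Sorting and prefix sums on $n^{O(1)}$ records take $O(1)$ deterministic rounds and linear total memory \cite{Goo99,GSZ11}. So do lookups, aggregation by key, copying, and packing small objects onto machines. We use these operations freely. A vertex \emph{knows} a list if the list is stored under its name.

We fix $\delta=\rho/C_0$ for a large absolute constant $C_0$, and set $k=\lceil n^\delta\rceil$. The exponent in $k^{O(1)}$ is always an absolute constant. Other hidden constants may depend on $\rho$, but not on $\eps$. We assume that $n$ is large, since otherwise the input fits on one machine. Unless stated otherwise, every procedure is deterministic and uses total memory $O(m)+nk^{O(1)}=O(m+n^{1+\rho})$.

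\paragraph{Spanners and Hitting Sets.}

\begin{theorem}[\cite{CDMV26}]\label{thm:spanner}
Given an integer $r\ge1$ and a graph with $N$ vertices, $M$ edges and positive integer weights bounded by $N^{O(1)}$, an $O(r)$-spanner with $O(N^{1+1/r})$ edges can be computed deterministically in $O(1)$ rounds, with $O(N)$ memory per machine and $O(M+N)$ total memory.
\end{theorem}

The next lemma is a routine use of conditional expectations, as in \cite{CPS20,CDMV26}.

\begin{lemma}\label{lem:hit}
Let $1\le K\le k$. Suppose that we are given at most $n$ subsets of $V$, each of size between $K$ and $k$, and at most $nK^{4/3}$ pairs of distinct vertices. In $O(1)$ rounds we can find a set $A$ of $O(nK^{-2/3})$ vertices that misses $O(nK^{-4/3})$ of the subsets and contains $O(n)$ of the pairs. In particular, we can find $O(nK^{-2/3})$ vertices that hit all the subsets.
\end{lemma}
\begin{proof}
Let $p\in[K^{-2/3},2K^{-2/3})$ be a power of two. Let $A$ be the union of four independent samples of $V$, each pairwise independent with rate $p$. This needs a seed of $O(\log n)$ bits. By Chebyshev's inequality, one sample misses a given subset with probability at most $1/(pK)\le K^{-1/3}$. A given pair lies in $A$ with probability at most $16p^2$. Hence
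\[
K^{2/3}|A|+K^{4/3}\cdot\#\{\text{missed subsets}\}+\#\{\text{pairs in }A\}
\]
has expectation $O(n)$. It is a sum of terms, each determined by the seed and by one vertex, subset or pair. Fix the seed $\lfloor\log k\rfloor$ bits at a time, each time summing the conditional expectations over the machines and choosing the best extension. This takes $O(1/\delta)$ steps. For the last assertion, add a vertex from each missed subset.
\end{proof}

\paragraph{Cut Sparsifiers.}
Let $J$ be a multigraph with edge \emph{capacities}, which are unrelated to lengths. Write $\partial_J(S)$ for the capacity leaving $S$, $e_J(S,S')$ for the capacity between disjoint sets $S$ and $S'$, and $\vol_J(S)$ for the sum of the capacitated degrees in $S$. An \emph{$\eta$-sparsifier} of $J$ is a subgraph $J'$, with new capacities, that preserves every cut within a factor $1\pm\eta$. Since $2e(S,S')=\partial(S)+\partial(S')-\partial(S\cup S')$, it satisfies
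\begin{equation}\label{eq:cut}
|e_J(S,S')-e_{J'}(S,S')|\le\eta\cdot\vol_J(S\cup S').
\end{equation}
Every graph on $N$ vertices has an $\eta$-sparsifier with $O(N/\eta^2)$ edges \cite{BSS12}.\footnote{The algorithm of \cite{BSS12} finds one in deterministic polynomial time if polynomial scratch space is allowed. Exhaustive search finds one, with capacities rounded as in Lemma~\ref{lem:sparsify}, within the $O(n)$ words of a machine.}

\begin{lemma}\label{lem:sparsify}
Let $\eta=o(1)$, and let $c$ be a constant. Suppose that we are given several multigraphs, each with at most $\eta^4n$ vertices, at most $n\eta^{-c}$ edges, and integer capacities in $[1,n^{O(1)}]$. In $O(1)$ rounds and linear total memory, we can compute an $O(\eta)$-sparsifier of each, with $O(\eta^{-2})$ edges per vertex.
\end{lemma}
\begin{proof}
In each pass, sort the edges by graph, and let each machine sparsify its part of each graph whenever this reduces the size. A graph with $M\ge n$ edges occupies $O(M/n)$ machines, each of which keeps $O(\eta^2n)$ edges. So the graph shrinks by a factor $O(\eta^2)$. After $O(1)$ passes every graph fits on one machine, where we sparsify it once more. Each pass adds $O(\eta)$ to the error. After each pass we round capacities to multiples of $n^{-3}$. This changes a cut by at most $1/n$, which is negligible, since nonzero cuts have capacity at least $1/2$.
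\end{proof}

\section{The General Framework}\label{sec:framework}

\begin{definition}
Let $2\le K\le k$. A \emph{$(K,R,R')$-test} declares each vertex $v$ to be \emph{resolved} or \emph{marked}.
\begin{itemize}
\item If $v$ is resolved, then $|B(v,R)|<K$, and $v$ knows this ball and its distance to each member.
\item If $v$ is marked, then it knows $K$ distinct vertices of $B(v,R')$, called its \emph{witnesses}.
\end{itemize}
A \emph{$(K,g)$-table} of a connected graph consists of a $(K,R,gR)$-test for every scale $R$. Its \emph{gap} is $g$.
\end{definition}

All vertices are marked once $R$ exceeds the diameter, and witnesses remain valid at larger scales. So only $O(\log n)$ tests of a table need to be computed. The next lemma lets us compute them in parallel, on separate copies of a graph with $O(nk)$ edges.

\begin{lemma}\label{lem:trim}
Let $G'$ consist of the $K$ lightest edges at each vertex of $G$. If $B(v,R)$ or $B_{G'}(v,R)$ has fewer than $K$ vertices, then every path of length at most $R$ from $v$ in $G$ lies in $G'$. Hence a $(K,R,R')$-test for $G'$ is also one for $G$.
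\end{lemma}
\begin{proof}
Suppose that $yz$ is the first edge of such a path outside $G'$. Then $y$ has $K$ edges in $G'$ of weight at most $w(yz)$. Their other endpoints lie in $B_{G'}(v,R)\subseteq B(v,R)$, a contradiction.
\end{proof}

\subsection{Exploring Sparse Graphs}

\begin{lemma}\label{lem:explore}
Let $K\le k$, and let $H_1,H_2,\dots$ be $k^{O(1)}$ weighted digraphs on $V$, with $O(n)$ arcs each. In $O(1)$ rounds, every $v$ can learn the $K$ vertices $u$ with the smallest values of $\min_i d_{H_i}(v,u)$, together with these values. Ties are broken by the name of $u$. The same holds for hop-limited distances.
\end{lemma}
\begin{proof}
Copy each $H_i$ to $k$ machines, each of which lists the $K$ nearest vertices for $\lceil n/k\rceil$ choices of $v$. Then merge the lists of each $v$. A vertex among the $K$ best overall is among the $K$ best in a graph that attains its minimum.
\end{proof}

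\begin{lemma}\label{lem:superset}
In $O(1)$ rounds, every vertex $v$ that knows a set $U\supseteq B(v,R)$ with $|U|<k$ can learn $B(v,R)$ and its distance to each member.
\end{lemma}
\begin{proof}
Look up the fewer than $k^2$ pairs in $U$ to obtain $G[U]$. This graph contains every shortest path from $v$ to a vertex of $B(v,R)$.
\end{proof}

\begin{lemma}[cf.\ \cite{BCCDL24}]\label{lem:hops}
Let $D\le k$ and $h$ be positive integers with $(Dh)^h\le k^2$. In a digraph on $V$ with positive lengths and $nk^{O(1)}$ arcs, every vertex can learn its $D$ nearest vertices under $h^5$-hop distance, and these distances, in $O(1)$ rounds.
\end{lemma}
\begin{proof}
Consider min-plus matrices with zero diagonal and positive entries elsewhere. Let $\overline A$ keep the $D$ smallest entries in each row of $A$, with ties broken by column. We claim that $\overline{AB}=\overline{\overline A\,\overline B}$. Let $(AB)(v,u)=A(v,x)+B(x,u)$ be an entry kept in $\overline{AB}$. If $B(x,u)$ were dropped, the $D$ columns kept in row $x$ of $B$ would precede $u$ in row $v$ of $AB$. If $A(v,x)$ were dropped, the $D$ columns kept in row $v$ of $A$ would precede $u$, because $B$ is zero exactly on its diagonal. So both entries are kept, which proves the claim.

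By induction, $\overline{A^h}=\overline{(\overline A)^h}$. To compute this matrix, split the arcs of $\overline A$ into $Dh$ pages of at most $\lceil n/h\rceil$ arcs. Every path with at most $h$ arcs lies in a union of $h$ pages. Apply Lemma~\ref{lem:explore}, with $h$-hop distances, to the $(Dh)^h$ unions. Five repetitions give $\overline{A^{h^5}}$.
\end{proof}

\subsection{Backbones}

Given a table, let $\tau(v)$ be the first scale at which $v$ is marked, and put $B_v=B(v,\tau(v)/2)$. The vertex $v$ knows $B_v$ with exact distances. (If $\tau(v)=1$, then $B_v=\{v\}$.) A \emph{backbone of stretch $\sigma$} is a graph $H$ on $V$ with $O(n)$ edges such that $d_H\ge d$ and
\[
d_H(u,v)\le\sigma\cdot d(u,v)\qquad\text{whenever }v\notin B_u .
\]

\begin{lemma}\label{lem:backbone}
Given a $(D,g)$-table with $g=O(1)$, a backbone of stretch $O(\log_D n)$ can be computed in $O(1)$ rounds.
\end{lemma}
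\begin{proof}
For all $x,y$ we have $|B(x,g\tau(x))|\ge D>|B_y|$, so the first ball is not contained in the second. Therefore
\begin{equation}\label{eq:tau}
\tau(y)\le 2d(x,y)+2g\tau(x).
\end{equation}
Use Lemma~\ref{lem:hit} to find a set $X$ of $\Theta(nD^{-2/3})$ vertices that contains a witness $p(v)$ of each $v$ at scale $\tau(v)$. We build a skeleton graph on $X$. For each edge $xy$ of $G$, and for each pair $x,y$ with $y\in B_x$, let $\omega$ be its known length, and add the edge $p(x)p(y)$ with length $g\tau(x)+\omega+g\tau(y)$. Theorem~\ref{thm:spanner} with $r=\lceil\frac32\log_Dn\rceil$ gives a spanner of the skeleton with $O(n)$ edges. Let $H$ be this spanner together with the edges $vp(v)$, of length $g\tau(v)$. Clearly $d_H\ge d$.

Let $v\notin B_u$, and follow a shortest path from $u$ to $v$. As long as the current vertex $x$ has $v\notin B_x$, step to the first later vertex $y$ outside $B_x$. Since $d(x,y)>\tau(x)/2$, inequality~\eqref{eq:tau} gives $\tau=O(d(x,y))$ on the whole step. So the skeleton joins $p(x)$ to $p(y)$ by at most two edges, of total length $O(d(x,y))$. Likewise, $d(u,v)>\tau(u)/2$ gives $\tau=O(d(u,v))$ on the whole path. Thus the final skeleton edge $p(x)p(v)$, and the edges $up(u)$ and $vp(v)$, have length $O(d(u,v))$. The spanner multiplies the total by $O(r)$.
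\end{proof}

\subsection{Reducing the Gap}

\begin{lemma}\label{lem:sqrt}
In a connected graph with $O(nk)$ edges, a $(k,g)$-table with $1\le g=O(\log n)$ can be turned into a $(k,O(\sqrt g))$-table in $O(1)$ rounds.
\end{lemma}
\begin{proof}
Let $h=\lceil\sqrt g\rceil+1$ and $D=\lceil k^{1/h}\rceil$. Then $(Dh)^h\le(2h)^hk\le k^2$.

We first compute a $(D,2)$-table. For a scale $R$, let $t$ be the largest integral power of two with $gt\le R$, and consider the given test at scale $t$. If $t<1$, regard each $x$ as resolved, with ball $\{x\}$. Form a digraph from the edges of $G$, arcs of exact length from each resolved $x$ to $B(x,t)$, and arcs of length $R$ from each marked $x$ to its witnesses. No arc is shorter than the distance between its ends.

Along a shortest path, two arcs from a resolved vertex either reach the end or advance by more than $t>R/(2g)$, with no error. So, using at most $4g+1\le h^5$ arcs, a vertex $v$ either reaches every member of $B(v,R)$ at its exact distance, or reaches the $k$ witnesses of a marked vertex within length $2R$. Apply Lemma~\ref{lem:hops}. If $v$ finds $D$ vertices within length $2R$, mark it. Otherwise its list contains $B(v,R)$ with exact distances, and $v$ is resolved.

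Lemma~\ref{lem:backbone} now gives a backbone $H$ of stretch $\sigma=O(h)$. For every scale $R$, the set
\[
U=B_H(v,\sigma R)\cup\bigl(B_v\cap B(v,R)\bigr)
\]
satisfies $B(v,R)\subseteq U\subseteq B(v,\sigma R)$. By Lemma~\ref{lem:explore}, $v$ can learn $U$, or $k$ of its members. If $|U|\ge k$, mark $v$. Otherwise resolve it by Lemma~\ref{lem:superset}.
\end{proof}

\paragraph{Summary.} Iterating Lemma~\ref{lem:sqrt} gives the following.

\begin{corollary}\label{cor:coarse}
There is a constant power of two $a_0\ge64$ with the following property. Let $j\ge1$ be an integer, and let $a\le R\le n^{O(1)}$ be scales with $a\ge a_0\min\{R,\log n\}^{2^{-j}}$. In any graph with $O(nk)$ edges, a $(k,R/a,R)$-test can be computed in $O(j)$ rounds.
\end{corollary}
\begin{proof}
Join vertex $1$ to all other vertices by edges of weight $R+1$. Balls of radius at most $R$ are unchanged, and the diameter becomes at most $2R+2$. Marking every vertex, with arbitrary witnesses, gives a table of gap $2R+2$. Alternatively, Theorem~\ref{thm:spanner} gives an $O(\log n)$-spanner with $O(n)$ edges, and Lemmas~\ref{lem:explore} and~\ref{lem:superset} turn it into a table of gap $O(\log n)$. Start from the smaller gap $g_0$. The recurrence $g_{i+1}=c\sqrt{g_i}$ of Lemma~\ref{lem:sqrt} gives $g_j\le c^2g_0^{2^{-j}}$, which is at most $a$ if $a_0$ is large enough. Output the test at scale $R/a$.
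\end{proof}

\section{Tests with Constant Gap}\label{sec:gap}

In this section $G$ has $O(nk)$ edges, of weight at most $W$. Let $R$ be a scale, and let $a$ be a power of $64$ such that
\begin{equation}\label{eq:hyp}
64\le a=O(\log^{1/4}n)\qquad\text{and}\qquad 2Wa^{17}\le R.
\end{equation}
Given a $(k,R/a,R)$-test, we compute a $(k,R,O(R))$-test in $O(1)$ rounds. Until the final step, \emph{resolved} and \emph{marked} refer to the given test. Set
\[
t=\frac Ra,\qquad s=\frac R{a^2},\qquad \Delta=\frac R{a^{17}},\qquad D=k^{1/a^2},\qquad b=10a^{16},\qquad h=3a^2 .
\]
Every edge has weight at most $\Delta/2$. Also $D\ge2^{\Omega(\sqrt{\log n})}$, so $D$ exceeds any fixed power of $\log n$, and in particular any fixed power of $a$, $b$ or $h$.

\subsection{A Sparse Emulator}

For $0\le j\le 5\log a$, let $\Delta_j=8^j\Delta$. Let $L_0=1$, and let $L_j=D^{(4/3)^{j-1}}$ for $j\ge1$. For the last index $j=5\log a$ we have $\Delta_j=s$. We also have $L_j\ge k$ there, since $(4/3)^{5\log a-1}\ge a^2$ for $a\ge64$.

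The \emph{fine type} of a resolved vertex $v$ is the least $j\ge0$ such that $|B(v,\Delta_{j+1})|<L_{j+1}$. Since $|B(v,t)|<k$, it exists, it is less than $5\log a$, and $v$ knows it. By minimality, $|B(v,\Delta_j)|\ge L_j$.

\begin{lemma}\label{lem:F}
In $O(1)$ rounds we can build a graph $F$ on $V$ with $O(nD)$ edges and $d_F\ge d$, with the following property. For every $v$ of fine type $j$ and every $y\in B(v,\Delta_j)$, there is a $v$--$y$ path in $F$ with at most three edges and length at most $9\Delta_j$.
\end{lemma}
\begin{proof}
Join each $v$ of fine type $0$ to the fewer than $D$ vertices of $B(v,\Delta_0)$, by edges of exact length. We handle the types $j\ge1$ in parallel.

Let $\mathcal P_j$ consist of the pairs $(x,x')$ of distinct vertices such that $x\in B(v,2\Delta_j)$ and $x'\in B(v,3\Delta_j)$ for some $v$ of type $j$. Fix $x$ and one such $v$. Every partner $x'$ of $x$ is within distance $5\Delta_j$ of $x$, and so lies in $B(v,\Delta_{j+1})$. Hence $|\mathcal P_j|\le nL_{j+1}=nL_j^{4/3}$.

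Apply Lemma~\ref{lem:hit}, with $K=L_j$, to $\mathcal P_j$ and to the balls $B(v,\Delta_j)$ of the vertices of type $j$. Let $A_j$ be the result. We add three kinds of edges.
\begin{enumerate}
\item If $A_j$ misses $B(v,\Delta_j)$, join $v$ to this ball by edges of exact length. There are $O(n/L_{j+1})$ such vertices, and each adds fewer than $L_{j+1}$ edges.
\item Each vertex $y$ that lies in a ball hit by $A_j$ chooses one vertex $p_j(y)\in A_j$ from such a ball. Add the edge $yp_j(y)$, with length $2\Delta_j$.
\item Add the $O(n)$ pairs of $\mathcal P_j$ that lie in $A_j$, with length $5\Delta_j$.
\end{enumerate}
No edge is shorter than the distance between its ends. The number of edges is at most $nD+O(n\log a)=O(nD)$. If the ball of $v$ is hit, the required path is $v,p_j(v),p_j(y),y$, with repeated vertices removed.
\end{proof}

\begin{lemma}\label{lem:Fpath}
Suppose that $d(x,y)\le t$, and that all vertices of some shortest $x$--$y$ path, except possibly $y$, are resolved. Then $F$ has an $x$--$y$ path with at most $b$ vertices and length at most $18d(x,y)+2s$.
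\end{lemma}
\begin{proof}
From the current vertex, of fine type $j$, step to the farthest vertex of the path within distance $\Delta_j$. Edges weigh at most $\Delta/2$, so every step except the last advances by more than $\Delta_j/2$. By Lemma~\ref{lem:F}, a step costs at most three edges and length $9\Delta_j$ in $F$. The last step costs at most $9s/8$. There are at most $2t/\Delta+1=2a^{16}+1$ steps.
\end{proof}

\subsection{Covering Small Sets}

The next lemma performs ball growing on a family of sets that may be much too large for one machine.

\begin{lemma}\label{lem:cover}
Let $Q\ge D$ and $\Gamma\ge Q^{32}$. Let $X\subseteq V$ satisfy $|X|\le n/\Gamma$, and let $\mu$ assign polynomially bounded nonnegative integers to the vertices of $X$. Let $\mathcal E$ be a family of at most $n\cdot\min\{k,\Gamma^{O(1)}\}$ nonempty subsets of $X$, each of size at most $b$. In $O(1)$ rounds we can compute a family of \emph{clusters} $C\subseteq X$ such that:
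\begin{enumerate}
\item every member of $\mathcal E$ is contained in a cluster;
\item any two vertices of a cluster are linked by a chain of $O(\log_Qn)$ successively intersecting members of $\mathcal E$;
\item $\sum_C\mu(C)=O(Q)\cdot\mu(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in iterations. Suppose that $M$ members are still uncovered. Let $J$ be the multigraph on $X$ that has a clique of unit capacities for each of them. Then $\vol_J(X)\le b^2M$. Put $\eta=\Gamma^{-1/4}$, and use Lemma~\ref{lem:sparsify} to collect an $O(\eta)$-sparsifier $J'$ on one machine. Send this machine also the measure
\[
\nu(S)=\frac{|S|}{|X|}+\frac{\mu(S)}{\mu(X)}+\frac{\vol_J(S)}{\vol_J(X)},
\]
in which a term with denominator zero is omitted.

The machine starts with $Y=X$. In step $p=1,2,\dots$, it picks a vertex of $Y$, and considers the hop balls $N_0\subseteq N_1\subseteq\cdots$ around it in $J'[Y]$. It finds the least $j$ with $\nu(N_{j+1})\le Q\nu(N_j)$. It defines the \emph{kernel} $X_p=N_j$ and the cluster $C_p=N_{j+1}$, and deletes $X_p$ from $Y$. It stops when $Y$ is empty.

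Since $\nu(N_0)\ge1/n$ and $\nu(X)\le3$, we have $j\le\log_Q(3n)$. Every edge of $J'$ lies in a member of $\mathcal E$, so property~2 holds. The kernels partition $X$, so $\sum_p\nu(C_p)\le3Q$. Consequently,
\begin{equation}\label{eq:overlap}
\sum_p|C_p|\le3Q|X|\le n,\qquad \sum_p\mu(C_p)\le3Q\mu(X),\qquad \sum_p\vol_J(C_p)\le3Q\vol_J(X).
\end{equation}

Call an edge \emph{bad} if it joins a kernel $X_p$ to a vertex that lies in a later kernel and outside $C_p$. The set $C_p\setminus X_p$ contains only vertices of later kernels. So the capacity of the bad edges of $J$ equals
\[
\sum_p\Bigl(\tfrac12\partial_J(X_p)-e_J(X_p,C_p\setminus X_p)\Bigr).
\]
By construction $J'$ has no bad edge, so the same expression for $J'$ is zero. By the definition of a sparsifier, \eqref{eq:cut} and~\eqref{eq:overlap}, the two expressions differ by $O(\eta Q)\vol_J(X)$. Since $b^2\le Q\le\Gamma^{1/32}$, the number of bad edges of $J$ is therefore
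\[
O(\eta Qb^2M)=O(\Gamma^{-3/16}M)\le\Gamma^{-1/8}M .
\]

If the clique of a member has no bad edge, then the member lies in $C_p$, where $X_p$ is the first kernel that meets it. Each member can check this by lookups. So at most $\Gamma^{-1/8}M$ members remain uncovered. After $O(1)$ iterations we have $M\le n/b^2$. Then $J$ fits on one machine, and a last iteration with $J'=J$ covers everything. Summing \eqref{eq:overlap} over the iterations gives property~3.
\end{proof}

\subsection{Routes and Pages}

Let $\ell=\log_{64}a$. For $0\le i\le\ell$, define
\[
s_i=64^is,\qquad Q_i=D^{64^i},\qquad K_0=1,\qquad K_i=D^{64^{2i}}\quad(i\ge1).
\]
Then $s_\ell=t$ and $K_\ell=k$. The \emph{coarse type} of a resolved vertex $x$ is the least $i\ge0$ such that $|B(x,s_{i+1})|<K_{i+1}$. As before, $i<\ell$ and $|B(x,s_i)|\ge K_i$.

Let $x$ have coarse type $i$, and let $y\in B(x,s_i)\setminus\{x\}$. If $F$ has an $x$--$y$ path with at most $b$ vertices and length at most $20s_i$, fix one, and call it a \emph{route of type $i$}. Any such path lies in $B(x,t)$, so $x$ can find its routes by looking up $F[B(x,t)]$. There are at most $nK_{i+1}\le nk$ routes of type $i$.

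A \emph{page} is a set of $O(n/h)$ edges of $F$. To \emph{flag} a vertex is to give it $k$ distinct vertices within distance $O(R)$. We flag all marked vertices, using their witnesses.

\begin{lemma}\label{lem:pages}
In $O(1)$ rounds we can flag further vertices and build, for each $i<\ell$, at most $Q_i^{4097}$ \emph{pages of type $i$}, so that every route of type $i$ with an unflagged first vertex lies in one page of type $i$.
\end{lemma}
\begin{proof}
The routes of type $0$ have at most $nK_1b$ edges in total, counted with repetition. Pack these routes whole into at most $1+K_1bh\le D^{4097}$ pages.

We handle the types $i\ge1$ in parallel. By Lemma~\ref{lem:hit}, find a set $X$ of $O(nK_i^{-2/3})$ vertices that hits $B(x,s_i)$ for every $x$ of coarse type $i$. Each vertex $y$ on a route of type $i$ picks one such route, with first vertex $x$, and one vertex $\pi(y)\in X\cap B(x,s_i)$. Thus $d(y,\pi(y))\le21s_i$. Let $\mathcal E$ consist of the images under $\pi$ of the vertex sets of the routes. For $z\in X$, let $\mu(z)$ be the sum of the $F$-degrees of the vertices in $\pi^{-1}(z)$. Then $\mu(X)=O(nD)$.

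Apply Lemma~\ref{lem:cover} with $Q=Q_i$ and $\Gamma=\sqrt{K_i}$. Its hypotheses hold, since $K_i\ge Q_i^{64}$, $|X|\le n/\Gamma$ and $K_{i+1}=\Gamma^{8192}$. Every route of type $i$ lies in $F[\pi^{-1}(C)]$ for some cluster $C$. Two vertices of a member of $\mathcal E$ are at distance at most $62s_i$ in $G$. So two vertices of $\pi^{-1}(C)$ are at distance
\[
O(s_i\log_{Q_i}n)=O(s\log_Dn)=O(R\log_kn)=O(R).
\]
The sets $\pi^{-1}(C)$ have total size at most $\sum_C\mu(C)=O(nDQ_i)$, so we can list them.

If $|\pi^{-1}(C)|\ge k$, flag all vertices of $\pi^{-1}(C)$. Each of them takes $k$ vertices from one such set. Otherwise, $F[\pi^{-1}(C)]$ has at most $\min\{k^2,\mu(C)\}$ edges. Since $k^2\le n/h$, we can pack these subgraphs whole into $O(DQ_ih)\le Q_i^2$ pages.
\end{proof}

\subsection{Analysis of the Size}

A sequence of pages, of types $i_1,\dots,i_p$, is \emph{admissible} if $\sum_js_{i_j}\le3R$. Equivalently, $\sum_j64^{i_j}\le h$.

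\begin{lemma}\label{lem:count}
There are $k^{O(1)}$ admissible sequences, and the union of each has $O(n)$ edges.
\end{lemma}
\begin{proof}
An admissible sequence has at most $h$ pages, which gives the second claim. There are at most $(\ell+1)^h\le D^h=k^3$ possible sequences of types. For each of them, the number of ways to choose the pages is at most
\[
\prod_jQ_{i_j}^{4097}=D^{4097\sum_j64^{i_j}}\le D^{4097h}=k^{3\cdot4097}.\qedhere
\]
\end{proof}

\subsection{Analysis of the Stretch}

Let $U(v)$ be the set of vertices within distance $60R$ of $v$ in the union of some admissible sequence. We have $v\in U(v)\subseteq B(v,60R)$.

\begin{lemma}\label{lem:U}
If $U(v)$ contains no flagged vertex, then $B(v,R)\subseteq U(v)$.
\end{lemma}
\begin{proof}
Let $u\in B(v,R)$, and fix a shortest $v$--$u$ path. Let $y$ be its first flagged vertex, or $u$ if there is none. All vertices before $y$ are resolved. It suffices to show that $y\in U(v)$, since then $y$ is unflagged and so equals $u$.

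Follow the path from $v$ to $y$. From the current vertex, of coarse type $i$, step to the farthest vertex of this subpath within distance $s_i$. Every step except the last advances by more than $s_i/2$. So the types $i_1,\dots,i_p$ of the steps satisfy $\sum_js_{i_j}\le2R+t\le3R$.

By Lemma~\ref{lem:Fpath}, the ends of a step of type $i$ are joined in $F$ by a path with at most $b$ vertices and length at most $18s_i+2s\le20s_i$. Hence they are joined by a route. Its first vertex is unflagged, so it lies in a page of type $i$. These pages form an admissible sequence, and their union contains a $v$--$y$ walk of length at most $60R$.
\end{proof}

\paragraph{Summary.} We can now compute the new test.

\begin{lemma}\label{lem:key}
Under \eqref{eq:hyp}, a $(k,R/a,R)$-test can be turned into a $(k,R,O(R))$-test in $O(1)$ rounds.
\end{lemma}
\begin{proof}
Build $F$, the routes and the pages. By Lemmas~\ref{lem:count} and~\ref{lem:explore}, every $v$ can learn $U(v)$, or $k$ of its members. If $|U(v)|\ge k$, mark $v$ with these members. Otherwise, if $U(v)$ contains a flagged vertex, mark $v$ with the $k$ vertices given to that vertex. In the remaining case, resolve $v$ by Lemmas~\ref{lem:U} and~\ref{lem:superset}.
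\end{proof}

\begin{theorem}\label{thm:tests}
In any input graph, $(k,R,O(R))$-tests for all scales $R\le n^{O(1)}$ can be computed in $O(T_W)$ rounds.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:trim}, we may assume that there are at most $nk$ edges, and handle the scales in parallel. Let $c_1=4(64a_0)^{34}$.

Suppose first that $R\ge c_1W^2$. Let $a$ be the least power of $64$ with $a\ge a_0\min\{R,\log n\}^{1/64}$. Then $a=O(\log^{1/64}n)$, and
\[
2Wa^{17}\le2\sqrt{R/c_1}\cdot(64a_0)^{17}R^{17/64}\le R .
\]
So \eqref{eq:hyp} holds. Apply Corollary~\ref{cor:coarse} with $j=6$, and then Lemma~\ref{lem:key}. This takes $O(1)$ rounds.

Now suppose that $R<c_1W^2$, and let $R'=2a_0R$. For some $j=O(T_W)$ we have $\min\{R',\log n\}^{2^{-j}}\le2$. Corollary~\ref{cor:coarse}, applied to $R'$ with $a=2a_0$, gives a $(k,R,2a_0R)$-test in $O(j)$ rounds.
\end{proof}

\section{Approximate Single Source Shortest Paths}\label{sec:sssp}

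Let $\eps\le1$ satisfy $1/\eps=O(\log n)$. We begin by applying Theorem~\ref{thm:tests} to the input graph. We then make the graph connected, by joining vertex $1$ to all others with edges of weight $W^*$, the least scale that is at least $4nW$. The tests at scales below $W^*$ remain valid. From scale $W^*$ on, we mark every vertex with arbitrary witnesses. This gives a $(k,O(1))$-table of the new graph, which we still call $G$. Final estimates of at least $W^*$ will be reported as $\infty$.

Lemma~\ref{lem:backbone} now provides a backbone $H$ of constant stretch $\sigma\ge1$, and balls $B_v$ with fewer than $k$ vertices. We copy $H$ to every machine.

\subsection{Regions and Landmarks}

Let $\lambda(u)$ be the least radius such that $|B_H(u,\lambda(u))|\ge n/k^8$. A \emph{region} is a set of fewer than $n/k^8$ vertices, and a \emph{layer} is a family of disjoint regions.

\begin{lemma}\label{lem:regions}
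There is a constant $c_2>0$ such that the following can be computed in $O(1)$ rounds:
\begin{enumerate}
\item a set $Z$ of at most $k^8$ \emph{landmarks}, with $d_H(u,Z)\le2\lambda(u)$ for all $u$;
\item at most $k^2$ layers, such that each ball $B_H(u,c_2\lambda(u))$ lies in one of their regions.
\end{enumerate}
\end{lemma}
\begin{proof}
Scan the vertices by increasing $\lambda$. Put $u$ in $Z$ if $B_H(u,\lambda(u))$ is disjoint from the balls of the earlier landmarks. This gives the first item.

For the second, fix a scale $r$, and start with $U=V$. To build a layer, set $Y=U$ and repeat the following until $Y$ is empty. Pick $x\in Y$, and find the least $j\ge0$ such that
\[
|Y\cap B_H(x,2(j+1)r)|\le k\,|Y\cap B_H(x,2jr)| .
\]
Then $j\le1/\delta$. Call $Y\cap B_H(x,2jr)$ a \emph{core}. Add its $r$-neighborhood in $H$ to the layer if this neighborhood has fewer than $n/k^8$ vertices. In either case, delete the core from $U$, and delete $B_H(x,2(j+1)r)$ from $Y$.

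Cores of one layer are more than $2r$ apart, so their neighborhoods are disjoint. Each layer removes at least a $1/k$ fraction of $U$, so $U$ is empty after $O(k\log n)$ layers. We do this for the $O(\log n)$ relevant scales, and add one layer of singletons.

The neighborhood of the core that contains $u$ lies between $B_H(u,r)$ and $B_H(u,(4/\delta+2)r)$. So it is kept whenever $(4/\delta+2)r<\lambda(u)$. Taking the largest such scale, or a singleton if there is none, proves the claim with $c_2=1/(8/\delta+4)$. The process needs $O(n)$ words, so the $i$th machine can run it locally and output the $i$th layer.
\end{proof}

\subsection{Relaxing the Regions}

A \emph{labeling} for a source set $S$ gives each vertex $v$ a source $s\in S$ and a value $\phi(v)\ge d(s,v)$. All values are integers bounded by $n^{O(1)}$. Every update below passes the source of some vertex $u$ to $v$, with value $\phi(u)$ plus an upper bound on $d(u,v)$, and keeps the better label. So labelings remain valid, and we track only their values.

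\begin{lemma}\label{lem:relax}
Given $q\le n/k^{10}$ labelings, we can replace each labeling $\phi$ by a labeling $\phi'$ such that
\[
\phi'(v)\le\phi(u)+(1+\eps)w(P)
\]
for every $u$--$v$ path $P$ of $G$ that lies inside a region. This takes $O(1/\eps)$ rounds and total memory $O(m)+q^2nk^{O(1)}$.
\end{lemma}
\begin{proof}
Fix a labeling $\phi$ and a region $C$. Put $\theta=\eps/4$, $\eta=k^{-2}$ and $I=\lceil4\sigma/(\delta\theta)\rceil$. Call an edge $uv$ of $G[C]$ \emph{short} if $v\in B_u$ or $u\in B_v$. There are at most $k|C|$ short edges, and all other edges satisfy $d_H(u,v)\le\sigma w(uv)$. Divide the edges of $G[C]$ into $O(\log^2n)$ classes, each with weights in an interval $[\omega,(1+\theta)\omega)$. Give every edge capacity $1$.

\textbf{Algorithm.} In iteration $i=1,\dots,I$, compute an $O(\eta)$-sparsifier of each class under the current capacities. Let $G_i$ consist of $H$, the short edges, and the edges of the sparsifiers with their original lengths. For $v\in C$, compute
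\[
\phi_i(v)=\min_{u\in C}\bigl(\phi(u)+d_{G_i}(u,v)\bigr).
\]
An edge $uv$ is \emph{violated} if $|\phi_i(u)-\phi_i(v)|>(1+3\theta)w(uv)$. Multiply the capacity of each violated edge by $k$. At the end, $\phi'(v)$ is the least value $\phi_i(v)$ over all iterations and all regions that contain $v$.

\textbf{Stretch.} In every iteration, each edge of $G[C]$ satisfies $|\phi_i(u)-\phi_i(v)|\le\sigma w(uv)$. Fix a class $J$ and an iteration $i$, and let
\[
Y_p=\{v\in C:p\theta\omega\le\phi_i(v)<(p+1)\theta\omega\}.
\]
An edge of the sparsifier joins $Y_p$ to $Y_{p+j}$ only if $j<1/\theta+2$. A violated edge joins them only if $1/\theta+2<j\le2\sigma/\theta+1$. For each of these $O(1/\theta)$ values of $j$, inequality~\eqref{eq:cut} gives $\sum_pe_J(Y_p,Y_{p+j})=O(\eta)\vol_J(C)$. So the violated edges carry an $O(\eta/\theta)\le1/k$ fraction of the capacity, and the total capacity at most doubles in each iteration.

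Capacities therefore stay below $2^In^2=n^{O(1)}$. Each edge is violated at most $I/\log k+2/\delta\le\theta I/\sigma$ times. It follows that the average $\bar\phi=\frac1I\sum_i\phi_i$ changes by at most $(1+4\theta)w(uv)$ across each edge $uv$ of $G[C]$. Since $\bar\phi(u)\le\phi(u)$, we obtain $\phi'(v)\le\bar\phi(v)\le\phi(u)+(1+\eps)w(P)$.

\textbf{Implementation.} We store the edges only once, in the block layout familiar from matrix multiplication. Split $V$ into $\xi=qk^{10}$ groups of $O(n/\xi)$ vertices. Arrange the edges so that those on any one machine run between a single pair of groups. This takes $O(m/n+\xi^2)$ machines.

For each of its $O(n/\xi)$ vertices, a machine receives the regions that contain it and all its values $\phi_i$ so far. This is $O(qk^2I\cdot n/\xi)=O(n)$ words, and it determines all capacities of the machine's edges. The machine sparsifies its edges for one labeling, region and class at a time. The regions of a layer are disjoint, so the results have total size
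\[
q\cdot k^2\cdot O(\log^2n)\cdot O(k^4n/\xi)=O(n).
\]
This serves as the first pass of Lemma~\ref{lem:sparsify}, which applies because $|C|\le\eta^4n$. For one labeling and region, the sparsifiers, short edges and labels take at most $k^5|C|\le n$ words. We pack these tasks onto $qk^{O(1)}$ machines, each of which holds $H$ and computes $\phi_i$ locally. So an iteration takes $O(1)$ rounds.
\end{proof}

A \emph{superstep} performs four operations on a labeling, in this order. It relaxes all pairs $(u,v)$ with $v\in B_u$, using exact distances. It relaxes all edges of $G$ once. It applies Lemma~\ref{lem:relax}. Finally, it relaxes all edges of $G$ again. Using the block layout for the edges, a superstep has the round and memory bounds of Lemma~\ref{lem:relax}. Let $c_3=c_2/\sigma$.

\begin{lemma}\label{lem:super}
Let $P$ be a shortest path that starts at $u$. Let $v$ be its first vertex with $d(u,v)>c_3\lambda(u)$, or its last vertex if there is none. A superstep turns $\phi$ into a labeling $\phi'$ with $\phi'(v)\le\phi(u)+(1+\eps)d(u,v)$.
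\end{lemma}
\begin{proof}
Consider the vertices of $P$ within distance $c_3\lambda(u)$ of $u$. Those in $B_u$ form a prefix. By the backbone property, the others lie in $B_H(u,c_2\lambda(u))$, and hence in one region. The four operations handle, in order, the prefix, the edge that leaves it, the subpath in the region, and the edge to $v$. Some of these parts may be empty.
\end{proof}

\subsection{Computing Distances}

Let $S$ be a nonempty source set, and put $\beta=\lceil4/(c_3\eps)\rceil$. Start with the labeling $\phi_S=d_H(S,\cdot)$, and with a labeling $\phi_z=d_H(z,\cdot)$ for each landmark $z$. Apply $2\beta$ supersteps to all of them.

Next, form a digraph on $Z\cup\{S\}$. For $x\in Z\cup\{S\}$ and $z\in Z$, the arc from $x$ to $z$ has length $\min_v(\phi_x(v)+d_H(v,z))$. A machine that holds $\phi_x$ can compute the arcs out of $x$. The digraph fits on one machine, which finds the distance $\Lambda(x)$ from $S$ to each $x$. The output for $v$ is
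\[
\tilde d(v)=\min_{x\in Z\cup\{S\}}\bigl(\Lambda(x)+\phi_x(v)\bigr).
\]
Each candidate value begins with a label of $\phi_S$. We report the source of that label, so the output is a valid labeling.

\begin{lemma}\label{lem:final}
For every $v$, we have $\tilde d(v)\le(1+2\eps)d(S,v)$.
\end{lemma}
\begin{proof}
Take a shortest path from $S$ to $v$, with first vertex $s$. Cut it into steps by applying the rule of Lemma~\ref{lem:super} repeatedly. A step that starts at $u$ and is not the last has length more than $c_3\lambda(u)$. Group the steps other than the last into blocks of $\beta$ consecutive steps, leaving fewer than $\beta$ of them over. Let $y_i$ be the first vertex of a shortest step in block $i$, for $i=1,\dots,p$. Then
\[
\sum_i\lambda(y_i)\le\frac{d(S,v)}{c_3\beta}\le\frac\eps4\,d(S,v).
\]
Choose landmarks $z_i$ with $d_H(y_i,z_i)\le2\lambda(y_i)$. Consecutive vertices of $s,y_1,\dots,y_p,v$ are at most $2\beta$ steps apart. Put $y_{p+1}=v$. Lemma~\ref{lem:super} gives
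\[
\phi_S(y_1)\le(1+\eps)d(s,y_1),\qquad \phi_{z_i}(y_{i+1})\le2\lambda(y_i)+(1+\eps)d(y_i,y_{i+1}).
\]
The walk $S,z_1,\dots,z_p$ in the digraph now shows that $\tilde d(v)\le(1+\eps)d(S,v)+4\sum_i\lambda(y_i)$.
\end{proof}

\paragraph{Summary.} Theorem~\ref{thm:sssp} is the case $q=1$ of the following theorem.

\begin{theorem}\label{thm:mssp}
Let $M=m+n^{1+\rho}$, and let $S_1,\dots,S_q\subseteq V$, where $q\le n$. For every $i$ and every vertex $v$ reachable from $S_i$, we can deterministically compute a source $s\in S_i$ and a value $\tilde d$ with
\[
d(s,v)\le\tilde d\le(1+\eps)d(S_i,v).
\]
This takes $O(T_W+1/\eps^2)$ rounds of linear MPC, with total memory $O\bigl(M+q\sqrt{Mn^{1+\rho}}\bigr)$.
\end{theorem}
\begin{proof}
Run the algorithm with $\eps/2$ in place of $\eps$. The backbone, regions and landmarks take $O(T_W)$ rounds. There are $O(1/\eps)$ supersteps, of $O(1/\eps)$ rounds each. Process the source sets in parallel batches of $q_0=\lceil\sqrt{M/n^{1+\rho}}\rceil$, each batch with its own copy of the graph. A batch has at most $q_0+k^8\le n/k^{10}$ labelings, and uses memory $O(m)+q_0^2nk^{O(1)}=O(M)$. There are $\lceil q/q_0\rceil$ batches.
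\end{proof}

\section{All-Pairs Shortest Paths}\label{sec:apsp}

Because Theorem~\ref{thm:mssp} reports sources, a standard isolation argument yields approximate bunches. For $A'\subseteq A\subseteq V$, let $Y_v=\{x\in A:d(v,x)<d(v,A')\}$. If $A'$ is sampled from $A$ with rate $p$, then w.h.p.\ $|Y_v|=O(p^{-1}\log n)$ for all $v$.

\begin{lemma}\label{lem:bunch}
Suppose that $|Y_v|\le K$ for all $v$. By applying Theorem~\ref{thm:mssp} to $O(K\log n)$ source sets, we can give each $v$ a list of $O(K\log n)$ vertices, with upper bounds on their distances from $v$. W.h.p., the list contains every $x\in A$ such that $(1+\eps)d(v,x)<d(v,A')$, with a bound of at most $(1+\eps)d(v,x)$.
\end{lemma}
\begin{proof}
Sample each source set from $A$ with rate $1/K$, and let $v$ list the labels it receives. For $x\in Y_v$, a sample meets $Y_v$ exactly in $x$ with probability at least $1/(eK)$. So w.h.p.\ some sample does, for all $v$ and $x$. For $x$ as in the statement, the corresponding label has value at most $(1+\eps)d(v,x)<d(v,A')$. Its source therefore lies in $Y_v$, and so equals $x$.
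\end{proof}

\subsection{Distance Oracles}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
As in \cite{TZ05}, sample $V=A_0\supseteq\dots\supseteq A_{r-1}$ with rate $n^{-1/r}$, and put $A_r=\emptyset$. Theorem~\ref{thm:mssp}, applied to $A_i$, gives each $v$ a pivot $p_i(v)$ and a value $\tilde d_i(v)$. Apply Lemma~\ref{lem:bunch} to each pair $A_{i+1}\subseteq A_i$, with $K=O(n^{1/r}\log n)$. In all we use $\tilde O(n^{1/r})$ source sets, which gives the bounds on size, rounds and memory.

On a query $(u,v)$, collect the pivots and lists of both vertices on one machine. Return the best bound through a pivot of one vertex that appears in a list of the other.

For the stretch, let $d(u,v)<\infty$, and start at $i=0$, where $\tilde d_0(u)=0$. If $(1+\eps)d(v,p_i(u))<d(v,A_{i+1})$, then the answer is at most
\[
\tilde d_i(u)+(1+\eps)\bigl(\tilde d_i(u)+d(u,v)\bigr).
\]
Otherwise $\tilde d_{i+1}(v)\le(1+\eps)^2(\tilde d_i(u)+d(u,v))$, and we continue at level $i+1$ with $u$ and $v$ exchanged. By induction, $\tilde d_i(u)\le i(1+\eps)^{2i}d(u,v)$ at level $i$. The first case occurs by level $r-1$, so the stretch is at most $(2r-1)(1+\eps)^{2r}$. It remains to rescale $\eps$ by a constant.
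\end{proof}

\subsection{The Congested Clique}

In the Congested Clique, each vertex is a processor that knows its incident edges, and each pair of vertices can exchange $O(\log n)$ bits per round. By Lenzen's routing \cite{Len13}, it simulates linear MPC with total memory $O(n^2)$ with constant overhead. We also use the following case of the sparse multiplication theorem of \cite{CLT20}: the min-plus product of two $n\times n$ matrices with $N_1$ and $N_2$ finite entries takes $O(1)$ rounds if $N_1N_2=O(n^3)$.

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
Fix $\rho=0.01$. The claim on SSSP follows from Theorem~\ref{thm:sssp}. For deterministic APSP, every vertex $u$ learns $B_u$ and the backbone of Section~\ref{sec:sssp}. It also learns a spanner with $O(n)$ edges, which identifies the unreachable vertices.

For the randomized claims, Theorem~\ref{thm:mssp} uses total memory $O(n^2)$ for $\tilde O(n^{0.48})$ source sets in any graph, and for $\tilde O(n^{0.7})$ source sets in a graph with $\tilde O(n^{1.52})$ edges. Suppose that we have estimates from every vertex of a set $A$. Each $u$ can announce its best vertex of $A$ and its estimate to that vertex. Every pair $u,v$ then obtains a \emph{pivot estimate} of at most $(1+O(\eps))(d(u,v)+2d(u,A))$.

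\textbf{Weighted graphs.} Sample $A$ with rate $n^{-0.52}$, and compute the pivot estimates. They give stretch $3+O(\eps)$ unless $(1+\eps)d(u,v)<d(u,A)$. In that case, w.h.p.\ $|B(u,d(u,v))|<K$, for a suitable $K=O(n^{0.52}\log n)$. By Lemma~\ref{lem:trim}, the graph $G'$ of the $K$ lightest edges at each vertex then preserves $d(u,v)$. Since $d_{G'}(u,A)\ge d(u,A)$, Lemma~\ref{lem:bunch}, applied in $G'$ to $A\subseteq V$, gives a $(1+\eps)$-approximation.

\textbf{Unweighted graphs.} We follow the case analysis of \cite{CDKL21,DP22}. Adjacent pairs are known. So consider a shortest $u$--$v$ path $P$ of length $L\ge2$, and note that $L+2\le2L$.

A random set $A_0$ of size $\tilde O(n^{0.48})$ contains a neighbor of every vertex of degree at least $n^{0.52}$. Compute estimates from all vertices of $A_0$. One matrix product gives every pair its best estimate through $A_0$. This is at most $(1+\eps)(L+2)$ if $P$ has a vertex of degree at least $n^{0.52}$.

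Otherwise, $P$ survives when we delete all edges at such vertices. The remaining graph has at most $n^{1.52}$ edges, and from now on we work in it. Sample $A$ with rate $n^{-0.3}$. Sample also a set $A_1$ of size $\tilde O(n^{2/3})$ that contains a neighbor $f(x)$ of every vertex $x$ of degree at least $n^{1/3}$. Compute estimates from all vertices of $A\cup A_1$, and the lists of Lemma~\ref{lem:bunch} for $A\subseteq V$. The lists form a matrix $\mathbf B$ with $\tilde O(n^{0.3})$ finite entries per row.

If $u$ or $v$ is within distance $(1+\eps)L/2$ of $A$, a pivot estimate is at most $(2+O(\eps))L$. Otherwise, take an edge $xy$ of $P$ with $d(u,x),d(y,v)\le L/2$. Then $x$ is in the list of $u$ and $y$ is in the list of $v$, both with $(1+\eps)$-approximate distances. There are two cases.
\begin{itemize}
\item The degree of $x$ is less than $n^{1/3}$. Let $\mathbf E$ be the matrix of the edges leaving vertices of such degree. Then $(\mathbf B\mathbf E)\mathbf B^{\mathsf T}$ has value at most $(1+\eps)L$ at $(u,v)$.
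\item The degree of $x$ is at least $n^{1/3}$. Let $\mathbf E'$ be the matrix of the edges $(z,f(z))$, and let $\mathbf D$ hold the estimates from $A_1$. Then $(\mathbf B\mathbf E')\mathbf D$ has value at most $(1+\eps)(L+2)$ at $(u,v)$.
\end{itemize}
The matrices $\mathbf B\mathbf E$, $\mathbf B\mathbf E'$ and $\mathbf D$ have $\tilde O(n^{1.64})$, $\tilde O(n^{1.3})$ and $\tilde O(n^{1.67})$ finite entries, respectively. So every product above has $N_1N_2=\tilde O(n^{2.97})$ and takes $O(1)$ rounds. All estimates are upper bounds on distances in $G$, and each pair takes the least one. Rescaling $\eps$ completes the proof.
\end{proof}

\end{document}
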